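# The Stokes operator on rough domains: $L^\infty$ estimates in every simply connected planar domain, and maximal regularity beyond the Helmholtz range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $L^\infty$ resolvent estimate for the Stokes operator on every simply connected planar domain, with a constant independent of the domain. On these domains the operator also has a bounded $H^\infty$-calculus and maximal regularity on $L^p_\sigma$ for $4/3<p<\infty$. For bounded Lipschitz domains in dimensions two and three, we remove the upper restriction on $p$ from the known maximal regularity theorems. Finally, we construct a bounded planar domain on which the resolvent estimate fails for every $p>2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a domain. A *test field* is a divergence-free element of $C_c^\infty(\Omega;\mathbb C^d)$. Let $L^p_\sigma$, $C_{0,\sigma}$ and $V$ be the closures of the test fields in $L^p$, $L^\infty$ and $H^1$. Fields are extended by zero. We write $[\cdot]_\alpha$ for the Hölder seminorm on $\mathbb R^d$ and $\langle\cdot\rangle_B$ for the average over $B$.

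The Stokes operator $A$ is the self-adjoint operator in $L^2_\sigma$ defined by the form $(\nabla u,\nabla v)$ on $V$. The Helmholtz projection $P$ is the orthogonal projection onto $L^2_\sigma$. Put
$$R_\lambda=(\lambda+A)^{-1},\qquad \Sigma_\theta=\{\lambda\ne0:|\arg\lambda|<\pi-\theta\},\qquad S_\omega=\{z\neq0:|\arg z|<\omega\}.$$

We study two estimates for test fields $f$. The first is
$$|\lambda|\,\|R_\lambda f\|_p\le C\|f\|_p\qquad(\lambda\in\Sigma_\theta). \tag{R$_p$}$$
The second is that, for every $\omega\in(0,\pi)$ and every bounded holomorphic $m$ on $S_\omega$,
$$\|m(A)f\|_p\le C\sup_{S_\omega}|m|\;\|f\|_p. \tag{H$_p$}$$
The first gives analyticity of the Stokes semigroup. The second is stronger and gives maximal regularity.

### Previous results

Abe and Giga [AG] and Abe, Giga and Hieber [AGH] established the $L^\infty$ theory in smooth domains. Smooth sector-like planar domains are treated in [BG]. Geng and Shen [GS] proved (R$_\infty$) for bounded Lipschitz domains in the plane and for $C^1$ domains in higher dimensions. Shen [S2] recently proved it for bounded Lipschitz domains in $\mathbb R^3$. The constants depend on the domain, and the proofs use a Neumann problem for the pressure. I know of no result for a general class of domains rougher than Lipschitz.

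On general bounded Lipschitz domains, (H$_p$) and maximal regularity were known for
$$\left|\frac1p-\frac12\right|<\frac1{2d}+\varepsilon_0(\Omega).$$
This is due to Kunstmann and Weis [KW] for $d\ge3$, building on Shen [S1], and to Gabel and Tolksdorf [GT] for $d=2$. The range ends just above $p=4$ when $d=2$ and just above $p=3$ when $d=3$. For larger $p$, the projection $P$ can be unbounded on $L^p$, and [GS, S2] give only (R$_p$). Liang [L] obtained maximal regularity for all $1<p<\infty$ when the boundary is $C^1$.

### New results

We consider two types of planar domains.

- **(S)** $\Omega\neq\mathbb R^2$ is simply connected, bounded or not.
- **(F)** $\Omega$ is bounded, and its complement has finitely many components, none of them a point.

Type (F) includes all bounded planar Lipschitz domains.

**Theorem 1.** *There is an absolute $\alpha\in(0,1)$ with the following property. If $\Omega$ is of type (S), $\lambda\in\Sigma_\theta$ and $f\in L^2_\sigma\cap L^\infty$, then*
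$$|\lambda|\,\|R_\lambda f\|_\infty+|\lambda|^{1-\alpha/2}[R_\lambda f]_\alpha\le C\|f\|_\infty ,$$
*where $C$ depends only on $\theta$. The same holds for type (F) with $C=C(\theta,\Omega)$. In both cases the Stokes semigroup is bounded analytic of angle $\pi/2$ on $C_{0,\sigma}$.*

**Theorem 2.** *Estimate (H$_p$) holds in each of the following cases.*

- *(a) $\Omega$ is of type (S) and $4/3<p<\infty$.*
- *(b) $\Omega$ is of type (F) and $2\le p<\infty$.*
- *(c) $\Omega\subset\mathbb R^d$ is a bounded Lipschitz domain, $d\in\{2,3\}$, and $\frac{2d}{d+1}-\varepsilon_0(\Omega)<p<\infty$. If $\Omega$ is convex, every $1<p<\infty$ is allowed.*

*In each case $A$ induces an operator $A_p$ on $L^p_\sigma$ with a bounded $H^\infty$-calculus of angle zero. For $1<q<\infty$, the solution of $u'+A_pu=f$, $u(0)=0$, satisfies*
$$\|u'\|_{L^q(0,\infty;L^p)}+\|A_pu\|_{L^q(0,\infty;L^p)}\le C\|f\|_{L^q(0,\infty;L^p_\sigma)}.$$
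*In case (a), all constants are independent of $\Omega$.*

The thresholds $4/3$ and $2d/(d+1)$ cannot be lowered; see §5 and [S2]. I do not decide the endpoint $p=4/3$ in (a).

**Theorem 3.** *(i) There is a bounded planar domain on which (R$_p$) fails, along a sequence $\lambda\to+\infty$, for every $2<p\le\infty$.*

*(ii) No single constant works in (R$_\infty$) for all bounded doubly connected planar domains.*

Theorems 1 and 3, and the planar part of Theorem 2 for $p\geq2$, use only classical tools. The three-dimensional part uses estimates from [GS, S2], stated in §4. The range $4/3<p<2$ in (a), and nothing else, uses the recent proof of Brennan's conjecture [O].

### Method

The starting point is the idea used by Leykekhman, Vexler and Wagner [LVW] for finite element error estimates. They eliminate the pressure with a stream function, treat $\Delta^2$ relative to the inner product $(\nabla\cdot,\nabla\cdot)$, and estimate the difference from an admissible comparison function.

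We apply this to the resolvent, comparing with a smoothed stream function of the datum. The difference $\phi$ satisfies a maximum principle, because $\lambda\phi-\Delta\phi$ is harmonic up to a bounded term. A logarithmic cutoff then closes the energy estimate. Neither step needs boundary regularity. Absorbing a supremum of local norms is in the spirit of the Masuda–Stewart method used in [AGH, GS].

## 2. Stream functions

In §§2–3, $\Omega$ is of type (S) or (F). Write $K=\mathbb R^2\setminus\Omega=K_0\cup\dots\cup K_n$ and $\delta=\operatorname{dist}(\cdot,K)$.

In case (S), put $n=0$ and $\rho=\infty$. In case (F), the $K_j$ are the components of $K$, with $K_0$ unbounded, and $2\rho>0$ is smaller than their diameters and mutual distances.

For $r\le\rho$, a disc of radius $r$ meets at most one $K_j$, and **every circle of radius $r$ centred on $K_j$ meets $K_j$**. In case (S), this holds because a circle in $\Omega$ cannot wind around a point of $K$.

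Let $\mathcal D$ consist of the $\varphi\in C_c^\infty(\mathbb R^2)$ that equal a constant $c_j(\varphi)$ near each $K_j$, with $c_0=0$. Every component of $K_0$ is unbounded, so the test fields are exactly the fields $\nabla^\perp\varphi=(\partial_2\varphi,-\partial_1\varphi)$ with $\varphi\in\mathcal D$.

Let $z\in K_j$ and $r\le\rho$, and let $U$ be $B(z,r)$ or $B(z,r)\setminus B(z,r/2)$. Integration along circles gives, for $1\le p\le\infty$,
$$\|\varphi-c_j\|_{L^p(U)}\le Cr\|\nabla\varphi\|_{L^p(U)},\qquad \|\nabla\varphi\|_{L^2(U)}\le Cr\|\nabla^2\varphi\|_{L^2(U)}. \tag{1}$$

Consequently, every $f\in L^2_\sigma$ equals $\nabla^\perp g$, where $g$ is an $H^1_{\rm loc}$ limit of elements of $\mathcal D$ and has limiting constants $c_j(g)$. The first inequality in (1) holds for $g$, by passing to the limit on almost every circle.

Let $X$ be the space of these stream functions for fields in $V$. Its elements are continuous, equal $c_j$ on $K_j$, and satisfy both inequalities in (1). On $X$ we have $(\nabla^2\phi,\nabla^2\varphi)=(\Delta\phi,\Delta\varphi)$.

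If $\phi\in X$, $B$ is a disc of radius at most $\rho$, and $\eta\in C_c^\infty(B)$, then
$$\eta(\phi-\ell)\in X. \tag{2}$$
Here $\ell=c_j(\phi)$ if $B$ meets $K_j$, and $\ell$ is any affine function if $B\subset\Omega$.

**Lemma 4.** *Let $f\in L^2_\sigma\cap L^p$, $1<p\le\infty$. There are test fields $f_k\to f$ in $L^2$ with $\|f_k\|_p\le C\|f\|_p$, where $C$ is absolute. They also converge in $L^p$ if $p<\infty$. They converge uniformly if $f$ is continuous and vanishes on $K$ and at infinity.*

*Proof.* Write $f=\nabla^\perp g$. Near $K_j$, replace $g$ by $c_j+\chi_s(g-c_j)$, where $\chi_s=0$ on $\{\delta<s\}$, $\chi_s=1$ on $\{\delta>2s\}$, and $|\nabla\chi_s|\le C/s$. If $\Omega$ is unbounded, also multiply by a standard cutoff between $B(z,t/2)$ and $B(z,t)$, for a fixed $z\in K$.

Cover $\{\delta<2s\}$ with bounded overlap by discs of radius $3s$ centred on $K$. By (1), the gradient changes in $L^p$ by at most
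$$C\|f\|_{L^p(\{0<\delta<3s\})}+C\|f\|_{L^p(\{|x-z|>t/2\})},$$
and likewise in $L^2$. Let $s\to0$ and $t\to\infty$, and mollify. ∎

The same cutoff shows that $\nabla^\perp g\in L^2_\sigma$ whenever $g$ is Lipschitz, compactly supported, zero on $K_0$ and constant on each $K_j$.

**Lemma 5.** *Let $\phi\in X$ and $G\in L^\infty$ satisfy $(\Delta\phi,\Delta\varphi)=(G,\Delta\varphi)$ for all compactly supported $\varphi\in X$. Then*
$$\|\nabla\phi\|_\infty+[\nabla\phi]_\alpha\le C\Big(\sup_x\|\nabla\phi\|_{H^1(B(x,1))}+\|G\|_\infty\Big).$$
*Here $\alpha>0$ is absolute and $C$ depends only on $s=\min(1,\rho)$.*

*Proof.* We use Widman's hole-filling argument. Normalize the bracket to be $1$, and set $E(x,r)=\int_{B(x,r)}|\nabla^2\phi|^2$.

Suppose that $2r\le s$ and that either $x\in K$ or $B(x,2r)\subset\Omega$. Test with $\eta(\phi-\ell)$ from (2), where $\eta$ is a standard cutoff between $B(x,r)$ and $B(x,2r)$. We have
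$$\nabla^2(\eta(\phi-\ell))=\eta\nabla^2\phi+\mathcal R,\qquad \|\mathcal R\|_2^2\le C\big(E(x,2r)-E(x,r)\big),$$
with $\mathcal R$ supported in the annulus. For $x\in K$ this follows from (1). In the interior case it follows from Poincaré's inequality on the annulus, for a suitable $\ell$. Thus
$$E(x,r)\le C_1\big(E(x,2r)-E(x,r)\big)+CrE(x,2r)^{1/2}.$$
Young's inequality gives $E(x,r)\le\vartheta E(x,2r)+Cr^2$, with $\vartheta=(C_1+\frac12)/(C_1+1)<1$.

Choose $\alpha\in(0,1)$ with $4^{-\alpha}>\vartheta$. Iteration yields
$$E(x,r)\le C(r/t)^{2\alpha}\big(E(x,t)+t^2\big)\qquad(r\le t\le s),$$
whenever $x\in K$ or $B(x,t)\subset\Omega$.

This proves $E(x,r)\le Cr^{2\alpha}$ for $r\le s$ if $x\in K$ or $\delta(x)\ge s/2$. For any other $x$, take a nearest point $z\in K$. If $\delta(x)\le r\le s/2$, use $E(x,r)\le E(z,2r)$. If $r<\delta(x)$, first apply the last display with $t=\delta(x)$. So the bound holds for all $x$, and Morrey's Dirichlet growth theorem finishes the proof. ∎

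## 3. Proof of Theorem 1

By Lemma 4 and linearity, we may take $f=\nabla^\perp g$ with $g\in\mathcal D$ real and $\|f\|_\infty=1$. Write $u=R_\lambda f=\nabla^\perp\psi$. Then
$$a(\psi,\varphi):=\lambda(\nabla\psi,\nabla\varphi)+(\Delta\psi,\Delta\varphi)=(\nabla g,\nabla\varphi)\qquad(\varphi\in X).$$

Rescale so that $|\lambda|=1$. In Steps 1–4 we assume that the rescaled $\rho$ is at least a number $r_*=r_*(\theta,n)\geq10$, chosen in Step 3. This is automatic in case (S). Constants in these steps depend only on $\theta$ and $n$. Fix a radial mollifier $\zeta$ supported in the unit disc.

**Step 1: a comparison function.** Put
$$I=\bigcup_j[c_j(g)-2,c_j(g)+2],\qquad \Theta(t)=\int_0^t\mathbf 1_{\mathbb R\setminus I},\qquad g_*=\zeta*\Theta(g).$$
The function $\Theta(g)$ is $1$-Lipschitz and is constant within distance $2$ of each $K_j$. Also $|\Theta(t)-t|\le4(n+1)$. Therefore $g_*\in\mathcal D$ and
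$$|g-g_*|+|\nabla g_*|+|\nabla^2g_*|\le C.$$
The difference $\phi=\lambda\psi-g_*\in X$ satisfies
$$a(\phi,\varphi)=(F,\Delta\varphi)\quad(\varphi\in X),\qquad F=\lambda(g_*-g)-\Delta g_*. \tag{3}$$
Here $F$ has compact support and $|F|\le C$. Define
$$N=1+\sup_x\|\nabla\phi\|_{H^1(B(x,1))}.$$
This is finite because $\nabla\phi\in H^1(\mathbb R^2)$. By Sobolev embedding, $\phi$ oscillates by at most $CN$ on every disc of radius $2$.

**Step 2: a maximum principle.** We claim that
$$\|\phi\|_\infty\le CN. \tag{4}$$

Let $H=\lambda\phi-\Delta\phi+F$. By (3), $(H,\Delta\varphi)=0$ for all $\varphi\in\mathcal D$. In particular, $H$ is harmonic in $\Omega$. The smooth function $h=\operatorname{Re}(\zeta*H)$ satisfies
$$h=\operatorname{Re}H\ \text{ on }\{\delta>1\},\qquad |h-\operatorname{Re}(\lambda\phi)|\le CN\ \text{ on }\mathbb R^2,\qquad\nabla h\in L^2(\mathbb R^2).$$
On $U_j=\{\operatorname{dist}(\cdot,K_j)<2\}$, the values of $h$ therefore lie in a closed interval $J_j$ of length $CN$ centred at $\operatorname{Re}(\lambda c_j(\phi))$. Put $J=\bigcup J_j$, and note that $0\in J_0$.

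Suppose that $h(x_1)\notin J$ for some $x_1$. Choose a smooth nondecreasing $\beta$ with $\beta(0)=0$, $\beta'\in C_c^\infty(\mathbb R\setminus J)$ and $\beta'(h(x_1))>0$. Then $\beta(h)$ is bounded, vanishes on $U_0$, is constant on each $U_j$, and is nonzero at $x_1$.

Let $\eta_t$ be a standard cutoff between $B(0,t)$ and $B(0,2t)$, so that $\|\nabla\eta_t\|_2\le C$. For large $t$, the function $\varphi=\eta_t\beta(h)$ belongs to $\mathcal D$, and its gradient is supported in $\{\delta\ge2\}$. Hence $\int\nabla h\cdot\nabla\varphi=0$, which gives
$$\int\eta_t\beta'(h)|\nabla h|^2\le C\|\beta\|_\infty\|\nabla h\|_{L^2(\{|x|>t\})}\longrightarrow0.$$
Thus $\beta(h)$ is constant, a contradiction.

So $h(\mathbb R^2)$ is an interval that lies in $J$ and meets $J_0$. It follows that $|h|\le CN$. The same argument for imaginary parts proves (4).

**Step 3: a logarithmic cutoff.** Let $B$ be a disc of radius at most $\rho$. Put $w=\phi-c_j(\phi)$ if $B$ meets $K_j$, and $w=\phi$ otherwise. By (4), $|w|\le CN$.

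For real $\eta\in C_c^\infty(B)$, set $v=\eta w$ and $e=2\nabla\eta\cdot\nabla w+w\Delta\eta$. Then
$$(\nabla w,\nabla(\eta^2w))=(\nabla v-w\nabla\eta,\ \nabla v+w\nabla\eta),$$
$$\eta\Delta w=\Delta v-e,\qquad \Delta(\eta^2w)=\eta(\Delta v+e)+2|\nabla\eta|^2w.$$
Test (3) with $\eta^2w$, which is allowed by (2). Use Young's inequality and the bound $|\lambda s+t|\ge c_\theta(s+t)$ for $s,t\ge0$. We obtain
$$\|\nabla v\|_{H^1}^2\le C\int\big(|\nabla\eta|^2+|\Delta\eta|^2\big)\big(|w|^2+|\nabla w|^2+|\Delta w|^2\big)+C\int(\eta^2+|\nabla\eta|^2)|F|^2.$$
Let $\kappa(\eta)=\sum_Q\sup_Q(|\nabla\eta|^2+|\Delta\eta|^2)$, summed over the unit lattice squares $Q$. Then
$$\|\nabla(\eta w)\|_{H^1}^2\le C\kappa(\eta)N^2+C\int(\eta^2+|\nabla\eta|^2)|F|^2. \tag{5}$$
We may subtract any constant from $F$ in (5), since $\int\Delta(\eta^2w)=0$.

Given $x_0$, take $B=B(x_0,r_*)$ and
$$\eta(x)=\chi\left(\frac{\log|x-x_0|}{\log r_*}\right),$$
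where $\chi$ is smooth, equals $1$ on $(-\infty,0]$, and vanishes on $[\frac12,\infty)$. Then $\eta=1$ on $B(x_0,1)$, and elsewhere $|\nabla\eta|+|\Delta\eta|\le C/(|x-x_0|\log r_*)$. Hence $\kappa(\eta)\le C/\log r_*$.

Taking the supremum over $x_0$ in (5) gives
$$N^2\le\frac{C}{\log r_*}N^2+Cr_*^2,$$
with $C$ independent of $r_*$. Fix $r_*$ with $C/\log r_*\le\frac12$. Then $N\le C$, and (4) gives $\|\phi\|_\infty\le C$.

**Step 4: the estimate.** Apply Lemma 5 with $G=F+\lambda\phi$. Since $\lambda u=\nabla^\perp\phi+\nabla^\perp g_*$, we get $\|u\|_\infty+[u]_\alpha\le C$. Undoing the scaling proves the estimate in case (S), and in case (F) for $|\lambda|\ge r_*^2/\rho^2$.

**Step 5: the remaining $\lambda$ in case (F).** We work on the original domain, with $\lambda$ bounded. The energy estimate and Poincaré's inequality give $\|\psi\|_{H^2}\le C$. Lemma 5, applied to $\psi$ with $G=\lambda\psi-g$, gives $\|u\|_\infty+[u]_\alpha\le C$. This suffices.

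**Step 6: the semigroup.** The field $u$ is Hölder continuous and square integrable, so it vanishes at infinity. It vanishes on $K$ by the second inequality in (1). By Lemma 4, $u\in C_{0,\sigma}$.

For test fields, $\lambda R_\lambda f-f=R_\lambda\Delta f$ tends to zero uniformly as $\lambda\to+\infty$. So the $R_\lambda$ extend to the resolvent of a densely defined sectorial operator of angle zero on $C_{0,\sigma}$. ∎

The proof also gives an off-diagonal bound. From now on, $\varepsilon=|\lambda|^{-1/2}$.

**Lemma 6.** *Let $B$ be a disc of radius $r$, with $2\varepsilon\le r\le\rho/4$. If the test field $f$ vanishes on $2B$, then*
$$\langle|\lambda R_\lambda f|\rangle_B\le C\,\frac{\varepsilon}{r}\,\|f\|_\infty .$$

*Proof.* If $\rho<r_*\varepsilon$, this follows from Theorem 1. Otherwise normalize as above. On $\frac32B$, the functions $g$, $g_*$ and $F$ are constant. Subtract this constant from $F$ in (5), and take a standard cutoff between $B$ and $\frac32B$. It has $\kappa(\eta)\le C$, so $\|u\|_{L^2(B)}\le CN\le C$. Now apply Cauchy–Schwarz. ∎

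## 4. The estimate (H$_p$) for $p>2$

In this section $\Omega$ is of type (S), of type (F), or a bounded Lipschitz domain in $\mathbb R^3$.

We need three properties for test fields $f$ and balls $B$ of radius $r\le r_1$. Here $r_1=\infty$ in case (S), and otherwise $r_1=r_1(\Omega)>0$.

- **(A)** For some $\alpha>0$, $[\lambda R_\lambda f]_\alpha\le C\varepsilon^{-\alpha}\|f\|_\infty$ for all $\lambda\in\Sigma_\theta$.
- **(B)** If $f=0$ on $2B$ and $2\varepsilon\le r$, then $\langle|\lambda R_\lambda f|\rangle_B\le C(\varepsilon/r)^{1/2}\|f\|_\infty$.
- **(C)** There is a splitting $f=f_1+f_2$ into test fields, with $f_2=0$ on $2B$ and $|f_1|\le C\|f\|_\infty\mathbf 1_{CB}$.

In the plane, take $r_1=\rho/4$. Theorem 1 and Lemma 6 give (A) and (B). For (C), take $f_1=\nabla^\perp(\chi(g-c))$, with $\chi$ a standard cutoff between $2B$ and $3B$. Here $c=c_j(g)$ if $3B$ meets $K_j$. Otherwise $c$ is the value of $g$ at the centre of $B$.

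### 4.1. Three-dimensional Lipschitz domains

Let $\delta$ again denote the distance to $K=\mathbb R^3\setminus\Omega$. We use the following known results, for $f\in L^2_\sigma\cap L^\infty$ and $u=R_\lambda f$. The numbers $r_0>0$ and $q>3$ depend on $\Omega$.

**(Q1)** [S2, Theorem 1.1] $\|\lambda u\|_\infty\le C\|f\|_\infty$.

**(Q2)** [S2, Lemma 4.3] Let $\varepsilon\le s<r_0$. The following are at most $C(\varepsilon^{-1}\|u\|_\infty+\varepsilon\|f\|_\infty)$:

- the average $\langle|\nabla u|^q\rangle_{B(x,s)}^{1/q}$, if $x\in\partial\Omega$ or $B(x,2s)\subset\Omega$;
- the surface average $\langle|\nabla u|^2\rangle^{1/2}_{B(x,s)\cap\partial\Omega}$, if $x\in\partial\Omega$.

**(Q3)** [GS; see §1, Steps 2–3] If $f$ is a test field, the associated pressure $\Pi$ is harmonic. For $0<\delta(x)<r_0$,
$$\delta(x)|\nabla\Pi(x)|\le C\sup_{z\in\partial\Omega,\ \delta(x)\le s<r_0}\langle|\nabla u|^2\rangle^{1/2}_{B(z,s)\cap\partial\Omega}.$$

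**(Q4)** [AG, Lemma 6.3] The field $f$ is an $L^2$ limit of test fields bounded by $C\|f\|_\infty$.

**(Q5)** [CM, Theorem 4.6] Every test field can be written as $f=\operatorname{curl}g+f_0$, with $g$ and $f_0$ smooth and supported in $\overline\Omega$. Moreover, $\|\nabla g\|_p+\|f_0\|_\infty\le C_p\|f\|_p$ for $1<p<\infty$. Indeed, $f\mapsto g$ is a pseudodifferential operator of order $-1$, and $f\mapsto f_0$ is smoothing.

*Proof of (A).* For $3\varepsilon<r_0$, (Q1) and (Q2) give $\langle|\nabla u|^q\rangle_{B(x,\varepsilon)}^{1/q}\le C\varepsilon\|f\|_\infty$ for all $x$. Morrey's inequality and (Q1) give (A), with $\alpha=1-3/q$, for all $f\in L^2_\sigma\cap L^\infty$.

For the remaining bounded set of $\lambda$, fix a large $\mu>0$ and write $u=R_\mu(f+(\mu-\lambda)u)$. Then $[u]_\alpha\le C(\|f\|_\infty+\|u\|_\infty)$. Interpolating $\|u\|_\infty$ between $[u]_\alpha$ and $\|u\|_2\le C\|f\|_2$ gives $[u]_\alpha\le C\|f\|_\infty$.

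*Proof of (B).* Let $\|f\|_\infty=1$, and take $r_1$ small. By (Q1)–(Q3),
$$|\nabla\Pi(x)|\le C\varepsilon/\delta(x)\qquad\text{if }\delta(x)\ge\varepsilon.$$
For $\delta(x)\ge r_0$, this uses the maximum principle.

Let $x\in B\cap\Omega$ and $s=\min(\delta(x),r)$. Suppose first that $s\ge2\varepsilon$. Take a standard cutoff $\eta$ supported in $B(x,s/2)$ with $\eta(x)=1$. Since $f=0$ there,
$$(\lambda-\Delta)(\eta u)=-\eta\nabla\Pi-2\sum_i\partial_i(u\,\partial_i\eta)+u\Delta\eta.$$
The fundamental solution $\Gamma(y)=e^{-\sqrt\lambda|y|}/(4\pi|y|)$ satisfies $\|\Gamma\|_1\le C\varepsilon^2$ and $\|\nabla\Gamma\|_1\le C\varepsilon$. Convolving and using (Q1), we get $|\lambda u(x)|\le C\varepsilon/s$.

If $s<2\varepsilon$, use (Q1) directly. In both cases $|\lambda u(x)|\le C(\varepsilon/s)^{1/2}$. Since $\Omega$ is Lipschitz, $\int_{B\cap\Omega}\delta^{-1/2}\le Cr^{5/2}$, and (B) follows.

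*Proof of (C).* If $3B\subset\Omega$, let $D'=2B$ and $D=3B$. If $3B$ meets $\partial\Omega$, use the boundary cylinders
$$D_s=\{|x'|<s,\ \gamma(x')<x_3<Ms\}.$$
Here $\gamma$ is a local Lipschitz graph function and $M$ is a fixed large constant. Take $D'=D_s\supset2B\cap\Omega$ and $D=D_{2s}$, with $s$ comparable to $r$. If $3B$ misses $\Omega$, there is nothing to prove.

The set $U=D\setminus\overline{D'}$ is a connected Lipschitz domain, with uniform character after rescaling. Choose a cutoff $\chi$ equal to $1$ near $\overline{D'}$ and $0$ near $\Omega\setminus D$, with $|\nabla\chi|\le C/r$. Then $\operatorname{div}(\chi f)=f\cdot\nabla\chi\in C_c^\infty(U)$ has mean zero.

Bogovskiĭ's operator gives $b\in C_c^\infty(U)$ with $\operatorname{div}b=f\cdot\nabla\chi$ and
$$\|b\|_\infty\le Cr^{1/4}\|\nabla b\|_4\le C\|f\|_\infty.$$
Take $f_1=\chi f-b$. ∎

### 4.2. A BMO estimate

Let $|m|\le1$ on $S_\omega$. We claim that
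$$\|m(A)f\|_{BMO(\mathbb R^d)}\le C\|f\|_\infty\qquad(f\in L^2_\sigma\cap L^\infty). \tag{6}$$

Mean oscillation on a fixed ball is continuous on $L^2$. By Lemma 4 or (Q4), we may therefore assume that $f$ is a test field with $\|f\|_\infty=1$. We may also replace $m$ by $m(z)\frac{kz}{1+kz}\frac{k}{k+z}$ and let $k\to\infty$. So we can assume that
$$m(A)=\frac1{2\pi i}\int_{\partial S_{\omega/2}}m(z)(z-A)^{-1}\,dz,$$
with the integral converging absolutely.

Let $B$ have radius $r$. If $r>r_1$, then $\Omega$ is bounded, and $\langle|m(A)f|\rangle_B\le C\|f\|_2\le C$.

Otherwise split $f$ by (C). The spectral theorem gives $\langle|m(A)f_1|\rangle_B\le|B|^{-1/2}\|f_1\|_2\le C$. By (A) and (B), the mean oscillation of $m(A)f_2$ on $B$ is at most
$$C\int_0^\infty\min\big\{(r\sqrt t)^\alpha,(r\sqrt t)^{-1/2}\big\}\frac{dt}t\le C.$$
This proves (6).

### 4.3. Interpolation

Since $P$ may be unbounded on $L^p$, we interpolate at the level of potentials, as is also done in [S2]. We use the Lipschitz truncation of Acerbi and Fusco.

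Let $Tf$ be the Fefferman–Stein sharp function of $m(A)f$. The sublinear operator $T$ is bounded from $L^2_\sigma$ to $L^2$, and $\|Tf\|_\infty\le C\|f\|_\infty$ by (6).

For a planar test field, write $f=\operatorname{curl}g:=\nabla^\perp g$ with $g\in\mathcal D$. In dimension three, use (Q5). The remainder $f_0$ lies in $L^2_\sigma\cap L^\infty$, so the two bounds for $T$ give $\|Tf_0\|_p\le C\|f\|_p$. In both dimensions it remains to prove
$$\|T\operatorname{curl}g\|_p\le C\|\nabla g\|_p. \tag{7}$$

In dimension three, put $K_0=K$, $c_0=0$ and $\rho=\infty$. The first inequality in (1) holds for $g$ on all balls centred on $K$, because $K$ occupies a fixed proportion of each such ball.

Let $G$ be the Hardy–Littlewood maximal function of $|\nabla g|$, and let $E_t=\{G\le t\}$. The usual telescoping argument gives $|g(x)-\langle g\rangle_{B'}|\le Cst$ whenever $x\in E_t$ lies in the closure of a ball $B'$ of radius $s$. So $g$ is $Ct$-Lipschitz on $E_t$.

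Let $x\in E_t$ and $z\in K_j$, with $s=|x-z|\le\rho$. Take $B'=B(z,s)$ and use (1) with $p=1$. This gives $|g(x)-c_j|\le Cst$. When $\rho=\infty$, it follows that $g$ is $Ct$-Lipschitz on $E_t\cup K$.

The same conclusion holds in case (F) if $E_t$ meets $\Omega$. Indeed, then $\|g\|_1\le C\|\nabla g\|_1\le Ct$. The preceding bounds and (1) give $|g|\le Ct$ on $E_t\cup K$, which handles pairs at distance greater than $\rho$.

Let $g_t$ be a $Ct$-Lipschitz extension of $g|_{E_t\cup K}$. If $E_t$ misses $\Omega$, take $g_t=0$ instead. In all cases $g_t$ has compact support, $\operatorname{curl}g_t\in L^2_\sigma$, and $\nabla g_t=\nabla g$ almost everywhere on $E_t$. Hence, for a large constant $C'$,
$$|\{T\operatorname{curl}g>C't\}|\le Ct^{-2}\|\nabla(g-g_t)\|_2^2\le Ct^{-2}\int_{\{G>t\}}G^2.$$
Multiply by $t^{p-1}$ and integrate in $t$. Since $p>2$, the maximal theorem gives (7).

As $m(A)f\in L^2$, the Fefferman–Stein inequality now proves (H$_p$). The estimate extends to all $f\in L^2_\sigma\cap L^p$. In the plane this follows from Lemma 4. In bounded Lipschitz domains it follows from the standard identity $L^2_\sigma\cap L^p=L^p_\sigma$.

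## 5. Completion of Theorem 2

### 5.1. Duality

Suppose that $p>2$ and that $P$ is bounded on $L^p$. For a test field $f$ and any $v\in C_c^\infty(\Omega;\mathbb C^d)$, §4 gives
$$|(m(A)f,v)|=|(f,m(A)^*Pv)|\le C\sup|m|\,\|f\|_{p'}\|v\|_p.$$
So (H$_{p'}$) holds.

On bounded Lipschitz domains with $d=2,3$, the projection $P$ is bounded for $2\le p<\frac{2d}{d-1}+\varepsilon_0$; see [FMM, GT]. On bounded convex domains it is bounded for all $1<p<\infty$ [GS0]. This gives the ranges in (c).

For (a), we use Brennan's conjecture, now proved in [O]; see also [BIPS]. It states that *if $\varphi$ maps a planar domain $D$ conformally onto the unit disc $\mathbb D$, then $\int_D|\varphi'|^p<\infty$ for $4/3<p<4$.*

The link between this conjecture and $L^p$ projections is known; see Hedenmalm [H]. We include a proof of the uniform statement that we need.

**Lemma 7.** *For type (S) and $2<p<4$, we have $\|Pv\|_p\le C_p\|v\|_p$, with $C_p$ independent of $\Omega$.*

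*Proof.* Let $\mathcal S$ be the class of normalized univalent functions on $\mathbb D$. We first show that
$$\sup_{\Phi\in\mathcal S}\int_{\mathbb D}|\Phi'|^t<\infty\qquad\text{for }t=2-p\ \text{ and }\ t=\frac{p-2}{p-1}. \tag{8}$$
By the distortion theorem, only the region near the unit circle matters.

*The positive exponent.* Here $0<t<2/3$. Choose $\gamma>0$ with $\sigma=(2+\gamma)t/(2-t)<1$. On $\{|z|>\frac12\}$, Hölder's inequality gives
$$\int|\Phi'|^t\le\Big(\int|\Phi'|^2|\Phi|^{-2-\gamma}\Big)^{t/2}\Big(\int|\Phi|^\sigma\Big)^{1-t/2}.$$
The first factor is uniformly bounded by a change of variables, since $|\Phi(z)|\ge|z|/4$. The second is uniformly bounded by Prawitz's inequality.

*The negative exponent.* Suppose that (8) fails for $t=2-p$. After rotations, there are $\Phi_k\in\mathcal S$ whose integrals over the right half-disc exceed $k^{3p}$.

On $\{|w|>1\}$, put $G_k(w)=1/\Phi_k(1/w)-b_k$, with $b_k$ chosen so that $G_k(w)=w+O(1/w)$. Then $|G_k'(w)|\le16|\Phi_k'(1/w)|$. The area theorem gives $|G_k(w)-w|<1$ for $|w|\ge2$.

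Let $E_k$ be the union of $G_k([-10,-1))$ and the set omitted by $G_k$. It is a continuum in $\{\operatorname{Re}w\le3,\ |\operatorname{Im}w|\le3\}$ that meets $\{\operatorname{Re}w<-8\}$. Let $D$ be the component of
$$\{\operatorname{Re}w>-8\}\setminus\bigcup_{k\ge1}(E_k+20ki)$$
that contains $\{\operatorname{Re}w>3\}$. It is simply connected. Let $\varphi:D\to\mathbb D$ be conformal with $\varphi(10)=0$.

The functions $h_k(w)=-\log|\varphi(G_k(w)+20ki)|$ are positive and harmonic on $\{1<|w|<6\}\setminus(-6,-1)$, and they vanish on the unit circle. Comparison with the Green functions of the two half-planes gives $h_k\le C$ and $h_k(5)\ge ck^{-2}$.

By Harnack's inequality, reflection and Hopf's lemma, $|\nabla h_k|\ge ck^{-2}$ on a fixed set $W=\{1<|w|<1+c,\ \operatorname{Re}w>0\}$. Thus
$$\int_D|\varphi'|^p\ge c\int_W|\nabla h_k|^p|G_k'|^{2-p}\ge ck^{-2p}(k^{3p}-C)\longrightarrow\infty.$$
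This contradicts Brennan's conjecture and proves (8).

*The projection.* Let $\Phi$ map the upper half-plane conformally onto $\Omega$, and extend $\mathsf w=|\Phi'|^{2-p}$ evenly to the plane. Then $\mathsf w$ satisfies Muckenhoupt's condition with exponent $p$, with a constant depending only on $p$. For discs whose doubles miss the real axis, this is the distortion theorem. Every other disc lies in a comparable disc centred on the axis. There the condition follows from (8), by affine normalization and a Cayley transform.

The map $v\mapsto(D\Phi)^T(v\circ\Phi)$ is an $L^2$ isometry that sends $\nabla^\perp g$ to $\nabla^\perp(g\circ\Phi)$. So it intertwines the two Helmholtz projections. It also maps $L^p(\Omega)$ isometrically onto $L^p(\mathsf w)$ of the half-plane. The half-plane projection is given by reflection and Riesz transforms, which are bounded on $L^p(\mathsf w)$. ∎

By duality, (H$_p$) now holds in all the cases of Theorem 2.

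### 5.2. The operator $A_p$ and maximal regularity

For test fields, $m(A)f\in L^2_\sigma\cap L^p\subset L^p_\sigma$. Take $m(z)=\lambda/(\lambda+z)$ and argue as in Step 6. This gives a densely defined sectorial operator $A_p$ of angle zero.

As $\lambda\downarrow0$, we have $\lambda R_\lambda f\to0$ in $L^2$ for test fields. By (R$_p$) and density, the convergence holds weakly for every $f\in L^p_\sigma$. Hence $A_p$ is injective, and it has dense range by reflexivity. Estimate (H$_p$) is then its bounded $H^\infty$-calculus.

In particular, $\|A_p^{is}\|\le C_\omega e^{\omega|s|}$ for every $\omega>0$. The space $L^p_\sigma$ is UMD, as a closed subspace of $L^p$. The Dore–Venni theorem, in the form of [PS], gives maximal regularity on $(0,\infty)$. The constant is uniform in case (a), because the same theorem applies to the $\ell^p$ direct sum of the operators for any sequence of domains. ∎

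**Sharpness.** The following argument uses the obstruction identified in [S2]. On the slit disc $\mathbb D\setminus[0,1)$, consider in polar coordinates
$$v=\nabla^\perp\big((r^{-1/2}-r^{1/2})\sin(\vartheta/2)\big).$$
This field belongs to $L^p_\sigma$ for $1<p<4/3$. Its stream function is harmonic, so it annihilates all test fields, and hence also $V\subset L^{p'}_\sigma$. If (R$_p$) held, duality would give $R_\lambda v=0$, whereas density would give $\lambda R_\lambda v\to v\ne0$.

## 6. Proof of Theorem 3

The idea is that a bounded force with zero net flux can drive a nonzero flux along a channel. We force the flux of many long channels through one small aperture.

**Geometry.** Let $k\ge1$ be an integer, $0<a\le\frac12$ and $L\ge10k$. Use the coordinates $y=|x|-L$ and $s=L\arg x\in(-\pi L,\pi L]$. Put $Y=\{0<y<k\}$. Let $W$ be the union of:

- the disc $\{y\le0\}$;
- the circle $\{y=k\}$, minus an open arc of length $1$ centred at $s=\pi L$, called the gate;
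- the arcs $\{y=j,\ |s|\ge4k\}$, for integers $0<j<k$;
- the barrier $\{s=0,\ a\le y\le k\}$.

Let $\Omega$ be any bounded domain that contains $Y\setminus W$ and misses $W$. We show that, for $L=C_ak\log(2k)$, there is a test field $f$ with
$$|f|\le C\mathbf 1_Y,\qquad \|R_1f\|_p\ge c_p\,k\,a^{2/p-1}\quad(2<p\le\infty). \tag{9}$$
Only the constants marked with a subscript $a$ depend on $a$.

**A model flow.** Fix a polynomial $\Psi$ with
$$\Psi(0)=\Psi'(0)=\Psi''(0)=\Psi'(1)=0,\qquad\Psi(1)=\Psi''(1)=1.$$
In the channel $Y_j=\{j<y<j+1\}$, $0\le j<k$, put
$$\psi^0=j+\Psi(y-j),\qquad g^0=\psi^0-j-\Delta\psi^0,\qquad u^0=\nabla^\perp\psi^0.$$
Both $g^0$ and $u^0$ vanish on $\partial Y_j$. Extended by zero outside $Y$, they are bounded and Lipschitz with absolute constants. In each channel, $u^0-\Delta u^0=\nabla^\perp g^0$.

Let $\chi=\chi(s/k)$ be a cutoff equal to $1$ for $|s|\le k$ and $0$ for $|s|\ge2k$. The function $(1-\chi)g^0$ vanishes outside $Y\setminus W$. Cutting off and mollifying it gives a test field $f$ with
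$$|f|\le C\mathbf 1_Y,\qquad\|f-\nabla^\perp g^0\|_2\le Ck.$$

Let $u=R_1f$. For $v\in V$, integration by parts in each channel gives
$$(u-u^0,v)_{H^1}=(f-\nabla^\perp g^0,v)-\sum_j\int_{\partial Y_j}\partial_\nu u^0\cdot\bar v.$$
The trace of $v$ vanishes on these circles except on a set of total length at most $Ck^2$. The trace inequality in the channels therefore gives
$$|(u-u^0,v)_{H^1}|\le Ck\|v\|_{H^1}. \tag{10}$$

**An admissible comparison flow.** Choose a smooth $\beta$ that vanishes on $(-\infty,\frac18]$ and equals $1$ on $[\frac14,\infty)$. In $Y$, put
$$b=\beta\Big(\frac{y}{\sqrt{a^2+s^2}}\Big),\qquad\psi^1=\chi\,kb+(1-\chi)\psi^0.$$
Extend $\psi^1$ by $0$ on the inner disc and by $k$ for $y\ge k$. This function is $C^{1,1}$. It is constant, with zero gradient, on each component of the complement of $Y\setminus W$. The cutoff in Lemma 4 thus shows that $u^1=\nabla^\perp\psi^1\in V$.

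We have $|\nabla b|+|\nabla^2b|\le C_a/(1+|s|)$, and these derivatives vanish unless $y\le1+|s|$. Since $\psi^1-\psi^0=\chi(kb-\psi^0)$ in $Y$,
$$\|u^1-u^0\|_{H^1}^2\le C_ak^2\log(2k).$$
Taking $v=u-u^1$ in (10) gives the same bound for $\|u-u^0\|_{H^1}^2$.

**The flux.** The stream function $\psi$ of $u$ is continuous. It is constant on each component of $W$, as a locally uniform limit of stream functions of test fields. Let $Q$ be its value on the outer arc minus its value on the inner disc.

For almost every $|s|<L$,
$$Q-k=\int_0^k\partial_y(\psi-\psi^0)\,dy.$$
Cauchy–Schwarz and integration in $s$ give $L|Q-k|^2\le C_ak^3\log(2k)$. Take $L$ to be a sufficiently large multiple, depending on $a$, of $k\log(2k)$. Then $|Q|\ge k/2$.

The barrier is attached to the outer arc, and its tip is at distance $a$ from the inner disc. Morrey's inequality gives $|Q|\le C_pa^{1-2/p}\|u\|_p$. This proves (9).

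**Proof of (i).** Take $a=\frac12$. Since $|Y|\le Ck^2\log(2k)$, (9) gives
$$\frac{\|R_1f\|_p}{\|f\|_p}\ge c_p\,k^{1-2/p}(\log 2k)^{-1/p}\longrightarrow\infty\qquad(2<p\le\infty).$$
Choose disjoint closed discs inside $\mathbb D$ that converge to a boundary point. Place in the $k$-th disc a copy of the $k$-th obstacle $W$, scaled by a factor $t_k\to0$. Remove these copies from $\mathbb D$. The resulting set is open, and it is connected through the gates. By scaling, (R$_p$) fails along $\lambda=t_k^{-2}$ for every $p>2$.

**Proof of (ii).** Take $k=1$ and $\Omega=Y\setminus W$. This is an annulus with a radial slit attached to the outer circle, so it is doubly connected. By (9), the constant in (R$_\infty$) is at least $c/a$. Let $a\to0$. ∎
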